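\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym}

\newenvironment{proof}
      {\medskip\noindent{\bf Proof.}\hspace{1mm}}
      {\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Grid Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Colour the edges of the grid $K_n \times K_n$ with $r$ colours and call a rectangle alternating if each of its sides has the same colour as the side opposite. The grid Ramsey number $G(r)$ is the least $n$ for which an alternating rectangle cannot be avoided. In his 1988 proof of the Hales--Jewett theorem, Shelah showed that $G(r) \leq r^{\binom{r+1}{2}} + 1$, and later work improved this only by a factor of $1 - o(1)$. We settle the problem of showing that $G(r) = o(r^{\binom{r+1}{2}})$ by proving that there is a constant $c > 1$ with
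\[G(r) \leq c^{-r} r^{\binom{r+1}{2}}\]
for all large $r$. The main step is to show that an $r$-colourable graph contains exponentially more homomorphic copies of a certain complete bipartite graph on at most $r+1$ vertices than a random graph of the same density.
\end{abstract}

\section{Introduction}

Given natural numbers $N$ and $n$, the grid $K_N \times K_n$ is the graph on $[N] \times [n]$ in which two points are adjacent if they lie in the same row or in the same column. We call edges within a row horizontal and edges within a column vertical. Any two rows and any two columns span a rectangle. Once the edges are coloured, a rectangle is said to be alternating if its two horizontal edges have the same colour and its two vertical edges have the same colour. The grid Ramsey number $G(r)$ is the least $n$ for which every $r$-colouring of the edges of $K_n \times K_n$ contains an alternating rectangle.

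That $G(r)$ is finite is the first non-trivial case of the cube lemma, the tool with which Shelah \cite{S88} obtained primitive recursive bounds for the theorems of van der Waerden and of Hales and Jewett. His argument gives
\[G(r) \leq r^{\binom{r+1}{2}} + 1\]
and is very short. Fix $r+1$ columns. By the pigeonhole principle, two of the rows colour the $\binom{r+1}{2}$ pairs of these columns in the same way. Two of the $r+1$ vertical edges between these rows have the same colour, and this completes an alternating rectangle.

Graham, Rothschild and Spencer \cite{GRS90} asked whether $G(r)$ is bounded by a polynomial. Conlon, Fox, Lee and Sudakov \cite{CFLS15} showed that it is not, by proving that, for some $c > 0$,
\[G(r) > 2^{c (\log r)^{5/2}/\sqrt{\log \log r}}.\]

The upper bound, despite the simplicity of its proof, has hardly moved. Gy\'arf\'as \cite{G94} and Corsten \cite{Co17} subtracted lower order terms, using results on set systems with restricted intersections. Mili\'cevi\'c \cite{M20} then used a quasirandomness argument to gain a factor of the form $1 - r^{-C}$. All of these bounds are asymptotic to Shelah's, so they leave open the problem (see \cite{CFLS15, CFS15}) of showing that
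\[G(r) = o\big(r^{\binom{r+1}{2}}\big).\]
Our main result solves this problem, with an exponential factor to spare.

\begin{theorem} \label{IntroMain}
There is a constant $c > 1$ such that, for all sufficiently large $r$,
\[G(r) \leq c^{-r} r^{\binom{r+1}{2}}.\]
\end{theorem}

One cannot gain anything by running Shelah's argument with a different graph in place of $K_{r+1}$, because every graph which is not $r$-colourable has at least $\binom{r+1}{2}$ edges. The same fact lies behind Chv\'atal's observation \cite{EFRS78} that the size Ramsey number of a clique is attained by a complete graph. In that setting, Conlon \cite{C09} saved an exponential factor, for infinitely many clique sizes, by building the graph on-line in two phases. The saving is secured in the first phase and a complete graph is filled in only in the second. Our proof has a similar shape. Its first phase also resembles his treatment of $K_{t,t}$, where a very small imbalance in density is magnified by counting large complete bipartite graphs.

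In our case the imbalance comes from $r$-colourability. For a graph $H$, let $t_{a,b}(H)$ be the probability that independent, uniformly random vertices $u_1, \dots, u_a, w_1, \dots, w_b$ have $u_i$ adjacent to $w_j$ for all $i$ and $j$. We call $d = t_{1,1}(H)$ the density of $H$. It is always true that $t_{a,b}(H) \geq d^{ab}$, and random graphs show that this is asymptotically sharp. For $r$-colourable graphs, there is an exponential excess which is already visible on $r+1$ vertices.

\begin{theorem} \label{IntroBip}
There is a constant $c > 1$ such that, if $r$ is sufficiently large and $s = \lfloor (r+1)/3 \rfloor$, every $r$-colourable graph $H$ of density $d$ satisfies
\[t_{s,2s}(H) \geq c^{r} d^{2s^2}.\]
\end{theorem}

The closest earlier work is that of Mili\'cevi\'c \cite{M20}, to whom we owe the idea of playing quasirandomness against $r$-colourability in this problem. Strengthening a quasirandomness argument by counting larger subgraphs is also familiar from the work of Thomason \cite{T88} and Conlon \cite{C209} on diagonal Ramsey numbers.

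All logarithms below are natural. The numerical constants were chosen to keep the calculations short.

\section{Complete bipartite graphs}

Let $H$ be a graph with $n$ vertices. For an $a$-tuple $U$ of vertices, write $N(U)$ for the set of their common neighbours and put $\nu(U) = |N(U)|/n$. Then $t_{a,b}(H)$ is the average of $\nu(U)^b$ over all $a$-tuples $U$. Two applications of Jensen's inequality, as in the argument of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST54}, give
\begin{equation} \label{KST}
t_{a,b}(H) \geq t_{a,1}(H)^b = t_{1,a}(H)^b \geq d^{ab}.
\end{equation}

If $H$ is $r$-colourable, the obvious way to improve on (\ref{KST}) is to divide the colour classes into two halves, since the density between the halves may be made at least $(1 + 1/r)d$. However, confining each vertex to its own half costs a factor of $2^{a+b}$, and this outweighs the gain when $a + b \leq r+1$. We will instead look at a random copy of $K_{s,s}$, whose two sides automatically use disjoint sets of colours, and show that each side has small entropy. The use of entropy in counting problems of this kind is standard (see, for example, \cite{LS11}).

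All of our random variables take finitely many values. We write $\Ent(X)$ for the entropy of $X$ and $I(X;Y)$ for the mutual information of $X$ and $Y$. We need the chain rule and the fact that applying functions to $X$ and $Y$ cannot increase $I(X;Y)$. We also need Pinsker's inequality, in the following form: if $X'$ has the same distribution as $X$ and is independent of $Y$, then, for any set $\mathcal{E}$,
\begin{equation} \label{Pinsker}
I(X;Y) \geq 2 \big( \PP((X,Y) \in \mathcal{E}) - \PP((X',Y) \in \mathcal{E}) \big)^2.
\end{equation}
These facts may all be found in \cite{CT06}.

The following lemma says that, if a random distribution often omits each colour entirely, then samples drawn from it are noticeably dependent.

\begin{lemma} \label{Sampling}
Let $m \geq 1$ and let $q = (q_1, \dots, q_r)$ be a random probability distribution on $[r]$. Given $q$, let $c_1, \dots, c_{m+1}$ be independent samples from $q$. Suppose that, for every $k \in [r]$,
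\[\PP(q_k = 0) \geq \PP(k \in \{c_1, \dots, c_m\}).\]
Then
\[I(c_{m+1}; c_1, \dots, c_m) \geq 2 \left(\frac{m^2}{(r+m)(r+2m)}\right)^2.\]
\end{lemma}

\begin{proof}
Let $g(x) = 1 - (1-x)^m$ and $h(x) = x^2/(1+x)$. The function $g$ is increasing on $[0,1]$, with $g(0) = 0$, and $h$ is increasing and convex on $[0, \infty)$. Put $p_k = \E[q_k]$. For each $k$ with $p_k > 0$, define
\[\sigma_k = \E[g(q_k)] \quad \mbox{and} \quad \tau_k = \frac{\E[q_k g(q_k)]}{p_k}.\]
Colours with $p_k = 0$ are never sampled, and for these we set $\sigma_k = \tau_k = 0$. Note that $\sigma_k$ is the probability that $k \in \{c_1, \dots, c_m\}$.

We will apply (\ref{Pinsker}) to the event that the last sample repeats an earlier one. This has probability
\[T = \PP(c_{m+1} \in \{c_1, \dots, c_m\}) = \sum_{k=1}^r \E[q_k g(q_k)] = \sum_{k=1}^r p_k \tau_k.\]
If $c_{m+1}$ is replaced by a copy which is independent of $c_1, \dots, c_m$, the probability becomes
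\[T' = \sum_{k=1}^r p_k \sigma_k.\]

Fix $k$ with $p_k > 0$ and let $\pi_k = \PP(q_k > 0)$. The hypothesis says that $0 < \pi_k \leq 1 - \sigma_k$. Since $g$ is increasing, any random variable $Z$ with values in $[0,1]$ satisfies Chebyshev's inequality $\E[Z g(Z)] \geq \E[Z] \E[g(Z)]$. Taking $Z$ to be $q_k$ conditioned to be positive, we get
\[\frac{p_k \tau_k}{\pi_k} \geq \frac{p_k}{\pi_k} \cdot \frac{\sigma_k}{\pi_k}.\]
Hence $\sigma_k \leq \pi_k \tau_k \leq (1 - \sigma_k) \tau_k$, that is, $\sigma_k \leq \tau_k/(1 + \tau_k)$. It follows that $\tau_k - \sigma_k \geq h(\tau_k)$. As the $p_k$ sum to $1$, the convexity of $h$ gives
\begin{equation} \label{Gap}
T - T' \geq \sum_{k=1}^r p_k h(\tau_k) \geq h(T).
\end{equation}

It remains to bound $T$ from below. For $0 \leq x \leq 1$, we have
\[(1-x)^m (1 + mx) \leq (1-x)^m (1+x)^m \leq 1,\]
so $g(x) \geq mx/(1+mx)$ and $x g(x) \geq h(mx)/m$. Whatever the value of $q$, convexity now implies that
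\[\sum_{k=1}^r q_k g(q_k) \geq \frac{1}{m} \sum_{k=1}^r h(m q_k) \geq \frac{r}{m} \, h\left(\frac{m}{r}\right) = \frac{m}{r+m}.\]
Therefore, $T \geq m/(r+m)$ and, by (\ref{Gap}),
\[T - T' \geq h\left(\frac{m}{r+m}\right) = \frac{m^2}{(r+m)(r+2m)}.\]
The lemma follows from (\ref{Pinsker}).
\end{proof}

We can now prove Theorem \ref{IntroBip} in the following explicit form.

\begin{theorem} \label{Bip}
Let $r$ and $s$ be positive integers with $s - 1 \leq r/3$. If $H$ is an $r$-colourable graph of density $d$, then
\[t_{s,2s}(H) \geq \exp\left(\frac{(s-1)^5}{13 r^4}\right) d^{2s^2}.\]
In particular, if $r$ is sufficiently large and $s = \lfloor (r+1)/3 \rfloor$, then $t_{s,2s}(H) \geq e^{r/3200} d^{2s^2}$.
\end{theorem}

\begin{proof}
We may assume that $d > 0$. Let $n$ be the number of vertices of $H$, fix a proper $r$-colouring of $H$ and write $t = t_{s,s}(H)$. Choose $U = (u_1, \dots, u_s)$ and $W = (w_1, \dots, w_s)$ uniformly at random from the $n^{2s} t$ pairs of $s$-tuples in which every $u_i$ is adjacent to every $w_j$. Then $U$ and $W$ have the same distribution and, given $U$, the vertices $w_1, \dots, w_s$ are independent and uniform on $N(U)$.

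We first relate $t_{s,2s}(H)$ to entropy. For each $s$-tuple $U_0$, we have $\PP(U = U_0) = n^{-s} \nu(U_0)^s/t$. By Jensen's inequality,
\[e^{-\Ent(U)} \leq \sum_{U_0} \PP(U = U_0)^2 = \frac{t_{s,2s}(H)}{n^s t^2}.\]
Since $\Ent(U) = \Ent(W)$ and, by (\ref{KST}), $t \geq d^{s^2}$, this gives
\begin{equation} \label{Deficit}
t_{s,2s}(H) \geq \exp\big(s \log n - \Ent(W)\big) \, d^{2s^2}.
\end{equation}

Let $c_i$ be the colour of $w_i$. By the chain rule,
\begin{eqnarray*}
\Ent(W) & = & \sum_{i=1}^{s} \Ent(w_i) - \sum_{m=1}^{s-1} I(w_{m+1}; w_1, \dots, w_m)\\
& \leq & s \log n - \sum_{m=1}^{s-1} I(c_{m+1}; c_1, \dots, c_m).
\end{eqnarray*}

Let $q_k$ be the proportion of the vertices of $N(U)$ which have colour $k$. Given $q = (q_1, \dots, q_r)$, the colours $c_1, \dots, c_s$ are independent samples from $q$. If one of $u_1, \dots, u_m$ has colour $k$, then no vertex of $N(U)$ has colour $k$, because the colouring is proper. As $U$ and $W$ have the same distribution, it follows that, for $1 \leq m \leq s-1$,
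\[\PP(q_k = 0) \geq \PP(\mbox{one of $u_1, \dots, u_m$ has colour $k$}) = \PP(k \in \{c_1, \dots, c_m\}).\]
We may therefore apply Lemma \ref{Sampling}. Since $m \leq r/3$, we have $(r+m)(r+2m) \leq 20 r^2/9$, and so
\[s \log n - \Ent(W) \geq \frac{81}{200 r^4} \sum_{m=1}^{s-1} m^4 \geq \frac{81 (s-1)^5}{1000 r^4} \geq \frac{(s-1)^5}{13 r^4}.\]
Together with (\ref{Deficit}), this proves the first statement. For the second, note that $s - 1 \geq (r-4)/3$ and $13 \cdot 3^5 = 3159 < 3200$.
\end{proof}

\section{Alternating rectangles}

Suppose that the edges of a grid have been coloured with $r$ colours. Each row then defines a colouring of the pairs of columns. For distinct rows $x$ and $y$, the agreement graph $H_{xy}$ has the columns as its vertices, with two columns adjacent if $x$ and $y$ give that pair the same colour. If we label each column with the colour of its vertical edge between $x$ and $y$, an alternating rectangle in these two rows is precisely an edge of $H_{xy}$ whose ends have the same label. Thus, in a colouring with no alternating rectangle, every agreement graph is $r$-colourable.

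This description (see \cite{CFLS15}) also shows that Shelah's bound is sharp when there are only $r+1$ columns. Take one row for each $r$-colouring of the pairs of columns. No agreement graph is complete, so each has a proper $r$-colouring, which we may copy onto the corresponding vertical edges. Any improvement must therefore come from choosing the columns with regard to the colouring. The next theorem shows that $r^r$ columns offer enough choice. Since $N \geq r^r$ for large $r$, it implies Theorem \ref{IntroMain}.

\begin{theorem} \label{Main}
Let $r$ be sufficiently large, let $n = r^r$ and let
\[N = \left\lfloor 1.0003^{-r} r^{\binom{r+1}{2}} \right\rfloor.\]
Then every $r$-colouring of the edges of the grid with $N$ rows and $n$ columns contains an alternating rectangle.
\end{theorem}

\begin{proof}
Suppose that there is no alternating rectangle, so that every $H_{xy}$ is $r$-colourable. Let $s = \lfloor (r+1)/3 \rfloor$. For disjoint non-empty sets of columns $A$ and $B$, partition the rows according to the colours they give to the $|A||B|$ pairs between $A$ and $B$, and let $m(A,B)$ be the size of the largest part. The pigeonhole principle gives $m(A,B) \geq N r^{-|A||B|}$. Let $K$ be the largest value of
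\[\frac{m(A,B)}{N r^{-|A||B|}}\]
over all such $A$ and $B$ with $|A| \leq s$ and $|B| \leq 2s$. The aim of the first phase is to show that $K$ is exponentially large. To do this, we choose distinct rows $x$ and $y$ uniformly at random and estimate $\E[t_{s,2s}(H_{xy})]$ in two ways.

Consider a fixed pair of columns and suppose that $N_i$ rows give it colour $i$. The probability that it is an edge of $H_{xy}$ is
\[\sum_{i=1}^r \frac{N_i (N_i - 1)}{N(N-1)} \geq \frac{N^2/r - N}{N^2} = \frac{1}{r} - \frac{1}{N}.\]
Writing $d_{xy}$ for the density of $H_{xy}$, we therefore have
\[\E[d_{xy}] \geq \left(1 - \frac{1}{n}\right)\left(\frac{1}{r} - \frac{1}{N}\right) \geq \frac{1}{r}\left(1 - \frac{1}{n} - \frac{r}{N}\right).\]
For large $r$, we have $2s^2 (1/n + r/N) \leq 1/2$. Hence, by Theorem \ref{Bip} and Jensen's inequality,
\begin{equation} \label{Lower}
\E[t_{s,2s}(H_{xy})] \geq e^{r/3200} \, \E[d_{xy}]^{2s^2} \geq \frac{1}{2} e^{r/3200} r^{-2s^2}.
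\end{equation}

For the second estimate, choose columns $u_1, \dots, u_s, w_1, \dots, w_{2s}$ uniformly at random, independently of one another and of $x$ and $y$. Then $\E[t_{s,2s}(H_{xy})]$ is the probability that every $u_i w_j$ is an edge of $H_{xy}$. Condition on the columns and put $A = \{u_1, \dots, u_s\}$ and $B = \{w_1, \dots, w_{2s}\}$. If $A$ and $B$ meet, the conditional probability is zero, since $H_{xy}$ has no loops. Otherwise, it is the probability that $x$ and $y$ lie in the same part of the partition defined by $A$ and $B$, which is at most
\[\frac{m(A,B) - 1}{N - 1} \leq \frac{m(A,B)}{N} \leq K r^{-|A||B|}.\]

We must allow for repeated columns. Write $|A| = s - a$ and $|B| = 2s - b$, so that $|A||B| \geq 2s^2 - 2s(a+b)$. If the $3s$ columns are revealed one at a time, then $a + b$ is the number which repeat an earlier entry of their own tuple. Each does so with conditional probability at most $2s/n$, so
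\[\E\big[r^{2s(a+b)}\big] \leq \left(1 + \frac{2s r^{2s}}{n}\right)^{3s} \leq 2,\]
where we used that $r^{2s}/n \leq r^{-(r-2)/3}$ and $r$ is large. It follows that
\begin{equation} \label{Upper}
\E[t_{s,2s}(H_{xy})] \leq K \, \E\big[r^{-|A||B|}\big] \leq 2 K r^{-2s^2}.
\end{equation}
Comparing (\ref{Lower}) and (\ref{Upper}), we see that $K \geq \frac{1}{4} e^{r/3200}$. Since $\log 1.0003 < 1/3300$, this implies that $KN > r^{\binom{r+1}{2}}$ for large $r$.

In the second phase, we fill in a complete graph. Fix $A$ and $B$ attaining the maximum in the definition of $K$. There is then a set $R$ of rows, all of which colour the pairs between $A$ and $B$ in the same way, with
\[|R| = K N r^{-|A||B|} > r^{\binom{r+1}{2} - |A||B|}.\]
As $|A| + |B| \leq 3s \leq r+1$, we may extend $A \cup B$ to a set $C$ of exactly $r+1$ columns. There are $\binom{r+1}{2} - |A||B|$ pairs in $C$ which do not lie between $A$ and $B$, so two distinct rows of $R$ agree on all of these pairs as well. The agreement graph of these two rows contains a complete graph on $C$ and so is not $r$-colourable. This contradiction completes the proof.
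\end{proof}

By a reduction from \cite{CFLS15}, the theorem carries over to the Erd\H{o}s--Gy\'arf\'as problem for triples. Given an $r$-colouring of the triples of a set of size $2G(r)$, regard half of its elements as rows and the other half as columns. Each edge of the grid involves either one row and two columns or two rows and one column, and we give it the colour of that triple. An alternating rectangle is then a set of four elements whose triples receive at most two colours. For large $r$, such a set therefore exists in every $r$-colouring of the triples of a set with at least $2 \cdot 1.0003^{-r} r^{\binom{r+1}{2}}$ elements.

\section{Conclusion}

Theorem \ref{IntroMain} shows that Shelah's bound has the wrong order of magnitude, but it does not determine the growth of $G(r)$. In particular, our upper bound is still of the form $r^{(1/2 + o(1)) r^2}$, and the following question seems to be the natural next step.

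\begin{problem}
Is there an $\epsilon > 0$ such that, for all sufficiently large $r$,
\[G(r) \leq r^{(1/2 - \epsilon) r^2}?\]
\end{problem}

This cannot be achieved by sharpening Theorem \ref{IntroBip}, which is best possible apart from the value of $c$. Indeed, the balanced complete $r$-partite graph has density $d = 1 - 1/r$, so $d^{e(F)} \geq e^{-(1/2 + o(1)) r}$ for every graph $F$ on at most $r+1$ vertices. No such $F$ can therefore appear with more than an exponential excess. To go further, one would need to use more about agreement graphs than their chromatic number and their average density.

One may also ask how many columns are needed before an exponential saving appears. We saw that there is no saving with $r+1$ columns. Our proof uses $r^r$, but only to ensure that repeated columns have little effect on the counts. We do not know whether a polynomial number of columns is enough.

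\end{document}
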